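\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\S{{\mathbb S}}
\def\CO{{\mathcal O}}
\def\CL{{\mathcal L}}
\def\CW{{\mathcal W}}
\def\one{{\bf 1}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\residue}{Residue}

\title[A spectral gap without exponential decay]{Spectral gap, growth of the resolvent, and failure of the resonance expansion for a trapping metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

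\begin{abstract}
We show that resonances do not always govern the large time behavior of waves. In every odd dimension $n\geq 23$, we construct a smooth metric on $\R^n$ which is Euclidean outside of a ball. We first prove that its Laplacian has a resonance free strip, and only finitely many resonances in the region $\im\lambda\geq-|\re\lambda|^{1/7}$. We then show that the cut-off resolvent is not polynomially bounded in any strip. Finally, we prove that the semiclassical Schr\"odinger group does not decay before times of order $h^{-1/7}$, and that the local energy of a generic wave with smooth compactly supported data does not decay faster than all powers of $t^{-1}$. Thus a spectral gap does not imply exponential decay, whatever loss of derivatives is allowed.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with the following question: does the position of the resonances decide how fast waves leave a bounded region? We show that the answer is negative, already for the Laplacian of a smooth metric on $\R^n$ which is Euclidean outside of a ball.

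For a semiclassical operator $P_h$, a cut-off $\chi$ in space and a cut-off $\psi$ in energy, a resonance expansion is an identity
\begin{equation}\label{i1}
\chi e^{-itP_h/h}\chi\psi(P_h)=-\sum_{z}\chi\residue\big(e^{-it\zeta/h}(P_h-\zeta)^{-1},\zeta=z\big)\chi\psi(P_h)+\CO(h^\infty)+\CO(h^{-K}e^{-\mu t}),
\end{equation}
where $z$ runs over the resonances close to $\supp\psi$ with $\im z\geq-\mu h$. It describes the evolution from times of order $|\ln h|$ on. Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ11} have proved \eqref{i1} when the trapped set is a non-degenerate maximum of the potential. Their result is our starting point.

For the wave equation in odd dimension, the counterpart of \eqref{i1} says that the local energy decays exponentially, at a rate given by the resonances. In non-trapping situations this goes back to Lax and Phillips \cite{LaPh} and Va\u{\i}nberg \cite{Va}. Ralston \cite{Ra} has shown that trapping forbids a decay which is uniform in the energy norm. Nevertheless, exponential decay with a loss of derivatives holds for many trapping geometries; see Ikawa \cite{Ik}, Christiansen and Zworski \cite{ChZw}, and Guillarmou and Naud \cite{GuNa}. In these works, as in \cite{BFRZ11} and in the spectral gap theorems of Nonnenmacher and Zworski \cite{NoZw} and Bourgain and Dyatlov \cite{BoDy}, the localization of the resonances comes with a polynomial bound on the resolvent below the real axis. It is this bound which allows one to shift a contour of integration.

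For a general trapped set, only exponential bounds are available there, and the results are much weaker. Tang and Zworski \cite{TaZw00} and Burq and Zworski \cite{BuZw} have obtained expansions for very large times, namely $t\geq h^{-L}$ in \cite{BuZw}. For an obstacle with a resonance free strip, Bony and Petkov \cite{BoPe} have proved a polynomial bound on the real axis, which gives a decay of the local energy but not an exponential one. One may ask whether these restrictions are due to the methods. The simplest case is that of an operator with no resonance in a strip. To our knowledge, it was not known whether its resolvent must be polynomially bounded in some smaller strip, nor whether waves with smooth data must decay exponentially.

We answer both questions in the negative with one metric, which is constructed in Section~\ref{s2}. In Section~\ref{s3}, we prove that it has a resonance free strip, and only finitely many resonances in
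\begin{equation*}
\big\{\lambda\in\C;\ \im\lambda\geq-|\re\lambda|^{1/7}\big\}.
\end{equation*}
In Section~\ref{s4}, we show that the cut-off resolvent reaches the size $\exp(c\beta|\lambda|^{1/7})$ in the strip of width $\beta$, for every $\beta>0$. In Section~\ref{s5}, we prove that the left hand side of \eqref{i1} keeps a norm close to $1$ as long as $t\ll h^{-1/7}$, although the sum over the resonances is empty. So \eqref{i1} is false in general, and some polynomial waiting time, as in \cite{BuZw}, is necessary. We also show that the local energy does not decay exponentially for generic data in $C_0^\infty$.

The mechanism is arithmetic. Near the trapped set, the metric is modeled on a compact quotient of a nilpotent group, and four momenta $Y_0,\ldots,Y_3$ evolve in such a way that $Y_0$ is conserved and $Y_{j-1}$ is the rate of change of $Y_j$. A geodesic can be trapped only if these momenta vanish. The quotient is built on the ring $\Z[\sqrt2]$, and the irrationality of $\sqrt2$ forces $|Y_0|\geq h$ for the relevant waves of frequency $1/h$. Each of these waves therefore drifts away from the trapped set within a time $\CO(h^{-2/3})$. It may stay there much longer than $|\ln h|$, but it never comes back to its initial state, and no resonance is formed. The propagator behaves like a large nilpotent Jordan block.

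Several ingredients have precedents. That the spectrum need not give the growth rate of a wave equation was shown, for non-self-adjoint equations on compact manifolds, by Renardy \cite{Re} and Lebeau \cite{Le}. Spectral instability of the resonances of a self-adjoint operator is the subject of \cite{BFRZ20}. A one-way drift in momentum is the reason why there are no resonances for the free Stark operator (Herbst \cite{He}) and for the complex potentials of Christiansen \cite{Ch}. Lattices made of pairs of conjugate algebraic integers appear in the example of Borel described by Smale \cite{Sm}, and the Fourier analysis of torus bundles that we use is close to that of Bolsinov, Dullin and Veselov \cite{BoDuVe}. Monotone ends with an inflection have been studied by Christianson and Metcalfe \cite{ChMe}. Finally, conjugation by the exponential of an escape function is the method of Helffer and Sj\"ostrand \cite{HeSj}, and Rouleux \cite{Rou} has used Gevrey regularity to get polynomial resonance free regions without trapping. The new point here is a bounded quantum escape function which increases on the trapped set itself, where no classical one can exist.

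Our example is a metric in high dimension. We do not obtain one in dimension three, nor for an obstacle or for $-h^2\Delta+V$ with the flat Laplacian. We do not claim that the exponents or the dimension are optimal.

\section{The metric and its resonances}\label{s2}

In the whole paper, $n\geq23$ is odd and $D=-i\partial$. Let $g$ be a smooth Riemannian metric on $\R^n$, Euclidean outside of a compact set. We set
\begin{equation*}
P=-\Delta_g,
\end{equation*}
and we denote by $p$ the principal symbol of $P$ and by $H_p$ its Hamiltonian vector field. The resolvent $R(\lambda)=(P-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ extends meromorphically from $\im\lambda>0$ to $\C$, and its poles are the resonances.

We use the following standard facts (see \cite[Chapter 4]{DyZw}). The set of resonances is symmetric with respect to the imaginary axis. It does not meet $\{\im\lambda\geq0\}$; at $\lambda=0$, this is because a $g$-harmonic function which tends to $0$ at infinity vanishes. Fix $\chi_\infty\in C_0^\infty(\R^n)$ equal to $1$ near the set where $g$ is not Euclidean. For each resonance $\lambda$ there is a resonant state, that is, a smooth function $u\neq0$ with
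\begin{equation}\label{a1}
(P-\lambda^2)u=0\qquad\text{and}\qquad(1-\chi_\infty)u=R_0(\lambda)[\Delta,\chi_\infty]u,
\end{equation}
where $R_0$ is the resolvent of the flat Laplacian.

For $\sigma>1$, let $G^\sigma$ be the Gevrey class of order $\sigma$, and let $G^{1+}=\bigcap_{\sigma>1}G^\sigma$. The subscript $0$ means compact support. The class $G^{1+}$ contains the analytic functions, and it is stable under products, inverses and analytic changes of variables. By the Denjoy--Carleman theorem, it contains cut-off functions and partitions of unity.

\subsection{An arithmetic nilmanifold}

Let $e_0,\ldots,e_3$ be the canonical basis of $\R^4$, and define $J$ by $Je_0=0$ and $Je_j=e_{j-1}$ for $j=1,2,3$. Let $\F=\R\times\R^4$, with the group law
\begin{equation*}
(a,b)\cdot(s,v)=(a+s,\,b+e^{aJ}v).
\end{equation*}
The points of $\F\times\F$ are written $(s^+,v^+,s^-,v^-)$. For $a=a_1+a_2\sqrt2\in\Z[\sqrt2]$, we set $a^\pm=a_1\pm a_2\sqrt2$, and we use the same notation componentwise for vectors. If $a\in6\Z[\sqrt2]$, the matrix $e^{aJ}$ has entries in $\Z[\sqrt2]$. Hence
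\begin{equation*}
\Gamma=\big\{(a^+,b^+,a^-,b^-);\ a\in6\Z[\sqrt2],\ b\in\Z[\sqrt2]^4\big\}
\end{equation*}
is a discrete cocompact subgroup of $\F\times\F$. The quotient $M=\Gamma\backslash(\F\times\F)$ is a compact analytic manifold of dimension $10$, and a torus bundle over a $2$-torus. We equip it with the measure $dm=ds^+dv^+ds^-dv^-$.

The ten operators
\begin{equation*}
X^\pm=D_{s^\pm},\qquad Y_j^\pm=(e^{s^\pm J}e_j)\cdot D_{v^\pm}\quad(0\leq j\leq3)
\end{equation*}
are left invariant, so they act on $M$. They are symmetric, and the corresponding vector fields form a frame. We denote this family by $\CW$, the symbol of $W\in\CW$ by $\xi_W$, and we set $|\xi|^2=\sum_{W\in\CW}\xi_W^2$. The only non-trivial commutators are
\begin{equation}\label{a2}
i[X^\pm,Y_j^\pm]=Y_{j-1}^\pm,\qquad j=1,2,3.
\end{equation}
Three of these operators play a special role:
\begin{equation*}
X=X^+,\qquad Y=Y_3^+,\qquad Z=Y_0^-.
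\end{equation*}

The lattice dual to $\{(b^+,b^-);\ b\in\Z[\sqrt2]\}$ is
\begin{equation*}
\CL=\big\{\big(\pi(k_1+k_2/\sqrt2),\,\pi(k_1-k_2/\sqrt2)\big);\ k_1,k_2\in\Z\big\}.
\end{equation*}
The product of the two coordinates is $\pi^2(2k_1^2-k_2^2)/2$. Therefore
\begin{equation}\label{a3}
|\ell_0^+\ell_0^-|\geq1\qquad\text{for all }(\ell_0^+,\ell_0^-)\in\CL\setminus\{0\}.
\end{equation}
A function on $M$ has a Fourier expansion in the fibers,
\begin{equation}\label{a4}
f=\sum_{\ell\in\CL^4}f_\ell(s^+,s^-)\,e^{i(\ell^+\cdot v^++\ell^-\cdot v^-)},
\end{equation}
where $\ell^\pm=(\ell_0^\pm,\ldots,\ell_3^\pm)$ and $(\ell_j^+,\ell_j^-)\in\CL$. The operator $Y_j^\pm$ multiplies $f_\ell$ by $\ell_j^\pm(s^\pm)$, where
\begin{equation*}
\ell_j^\pm(s)=\sum_{k=0}^j\ell_{j-k}^\pm\frac{s^k}{k!}.
\end{equation*}
In particular, the $Y_j^\pm$ are commuting self-adjoint operators, and a bounded function of them multiplies $f_\ell$ by the same function of the $\ell_j^\pm(s^\pm)$.

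\subsection{Definition of the metric}

By Whitney's theorem, $M$ embeds in $\R^{n-1}\subset\S^{n-1}$. Since $M$ is parallelizable, the normal bundle is stably trivial. Its rank $n-11$ exceeds $\dim M$, so it is trivial. Approximating a tubular neighborhood by an analytic embedding (see \cite[Chapter 2]{Hi}), we identify analytically
\begin{equation*}
M\times\{y\in\R^{n-11};\ |y|<2\}
\end{equation*}
with an open subset of $\S^{n-1}$. Let $\eta$ be the variable dual to $y$, and let $A_\S$ be the quadratic form of the round metric on $T^*\S^{n-1}$. Gluing with $A_\S$ by a partition of unity, we get two quadratic forms $A_0,A_1$ on $T^*\S^{n-1}$, of class $G^{1+}$, such that
\begin{equation*}
A_0=|\eta|^2+|\xi|^2,\qquad A_1=|\eta|^2+(1+|y|^2)|\xi|^2-\frac12(\xi_X+\xi_Z)^2\qquad\text{for }|y|\leq1,
\end{equation*}
$A_0$ is positive definite everywhere, and $A_1$ is positive definite outside of $M\times\{0\}$. The form $A_1$ is non-negative. It vanishes exactly where $y=\eta=0$, $\xi_X=\xi_Z$ and the eight other $\xi_W$ are zero.

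We use polar coordinates on $\R^n$. We set $r=|x|$ and $y_0=r-1$, and we denote by $\eta_0$ the dual variable. Choose $0<\delta_0<1/10$ such that $A_{\rm loc}=(1-y_0^3)A_0-y_0A_1$ is positive definite for $|y_0|\leq2\delta_0$. Let $\theta(r)\in[0,1]$ be a $G^{1+}$ function, supported in $|y_0|<2\delta_0$, equal to $1$ for $|y_0|\leq\delta_0$ and monotone on each side of $r=1$. Let $\kappa(r)>0$ be a $G^{1+}$ function on $]0,+\infty[$ with $\kappa'<0$, equal to $r^{-2}$ near $0$ and near $+\infty$, and such that
\begin{equation*}
\kappa A_\S\geq A_{\rm loc}\ \text{ for }-2\delta_0\leq y_0\leq-\delta_0,\qquad\kappa A_\S\leq A_{\rm loc}\ \text{ for }\delta_0\leq y_0\leq2\delta_0.
\end{equation*}
From now on, $g$ is the metric whose principal symbol is
\begin{equation}\label{a5}
p=\eta_0^2+A(r),\qquad A(r)=\theta A_{\rm loc}+(1-\theta)\kappa A_\S.
\end{equation}
It is Euclidean near $0$ and outside of a ball, and it is of class $G^{1+}$ on $\R^n$. Moreover,
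\begin{equation}\label{a6}
-\partial_rA=\theta(3y_0^2A_0+A_1)-(1-\theta)\kappa'A_\S+\theta'(\kappa A_\S-A_{\rm loc})
\end{equation}
is positive definite for $r\neq1$ and equal to $A_1$ for $r=1$.

In the region $\{|y_0|\leq\delta_0,\ |y|\leq1\}\times M$, the coefficients of $p$ in our frame depend only on $(y_0,y)$. The Riemannian volume is thus $\mu(y_0,y)\,dy_0\,dy\,dm$ with $\mu>0$ analytic, and
\begin{equation}\label{a7}
P=P_0+c_2\sum_{W\in\CW}W^2+\frac{y_0}2(X+Z)^2,\qquad P_0=\mu^{-1}\big(D_{y_0}\mu D_{y_0}+c_1D_y\cdot\mu D_y\big),
\end{equation}
with $c_1=1-y_0^3-y_0$ and $c_2=1-y_0^3-y_0(1+|y|^2)$.

Let $\Lambda_+\subset p^{-1}(1)$ be the set of points whose trajectory stays bounded as $t\to-\infty$, and let
\begin{equation*}
K=\big\{y_0=\eta_0=0,\ y=\eta=0,\ \xi_X=\xi_Z=\pm1/\sqrt2,\ \xi_W=0\text{ for }W\neq X,Z\big\}.
\end{equation*}

\begin{proposition}\label{p1}
The trapped set in $p^{-1}(1)$ is $K$, and $\Lambda_+$ is closed. Moreover,

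$i)$ As $t\to-\infty$, the trajectories of $\Lambda_+$ tend to $K$, and the other trajectories of $p^{-1}(1)$ tend to infinity.

$ii)$ On $\Lambda_+$, we have $r\geq1$, and $\eta_0>0$ wherever $r>1$.

$iii)$ Every neighborhood of $K$ contains $\Lambda_+\cap\{r\leq1+\delta\}$ for $\delta>0$ small enough.
\end{proposition}

The paper is organized as follows. The resonances are studied in Section~\ref{s3}. Section~\ref{s4} contains a construction of quasimodes and the lower bound on the resolvent. The consequences for the Schr\"odinger and wave equations are drawn in Section~\ref{s5}. The proof of Proposition~\ref{p1} is postponed to Appendix~\ref{sA}.

\section{Resonance free region}\label{s3}

The aim of this section is the following result.

\begin{theorem}[Resonance free region]\label{t1}
The operator $P$ has only finitely many resonances in
\begin{equation*}
\big\{\lambda\in\C;\ \im\lambda\geq-|\re\lambda|^{1/7}\big\}.
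\end{equation*}
In particular, each strip $\{\im\lambda\geq-\beta\}$ contains finitely many resonances, and there exists $\beta_0>0$ such that $\{\im\lambda\geq-\beta_0\}$ contains none.
\end{theorem}

The last assertions follow from the first one, since there are no resonances with $\im\lambda\geq0$. We prove the first one by contradiction. If it fails, there is a sequence of resonances
\begin{equation*}
\lambda_j=h_j^{-1}-i\beta_j,\qquad h_j\to0,\qquad0<\beta_j\leq h_j^{-1/7}.
\end{equation*}
Let $u_j$ be associated resonant states. We normalize them by $\|u_j\|_{L^2(B_1)}=1$, where $B_1$ is an open ball centered at $0$ which contains $\supp\chi_\infty$ and $\{|x|\leq2\}$. This is possible since, by \eqref{a1}, $u_j$ cannot vanish on $B_1$. We often omit the index $j$.

We first show that $u$ is concentrated on $\Lambda_+$, up to errors $\CO(e^{-h^{-9/10}})$. We then multiply $u$ by a weight of size $\exp(Ch^{-17/21})$ which creates a damping on $K$. The errors survive this multiplication, which would not be the case for errors $\CO(h^\infty)$. Green's formula then shows that $u$ is very small near $K$, and this is impossible.

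\subsection{Localization of the resonant states}

Let $\WF_\sigma$ denote the Gevrey wave front set of order $\sigma>1$ (see \cite[Section 8.4]{Ho} and \cite{Rod}). It is invariant under analytic changes of coordinates. If $\varphi\in G_0^\sigma$ and $\mathcal C$ is a closed cone such that $\supp\varphi\times\mathcal C$ does not meet $\WF_\sigma(U)$, then $|\widehat{\varphi U}(\zeta)|\leq Ce^{-c|\zeta|^{1/\sigma}}$ in $\mathcal C$ for some $c,C>0$. Conversely, such an estimate in an open cone excludes this cone from $\WF_\sigma(U)$ over the interior of $\{\varphi=1\}$. We quote the classical theorem on the propagation of Gevrey singularities (see \cite{Rod,Ta}).

\begin{theorem}\label{t2}
Let $\sigma>1$, let $g$ be a metric of class $G^\sigma$ with symbol $p$, and let $U$ be a distribution such that $(\partial_t^2-\Delta_g)U=0$ in an open set. Over this set, $\WF_\sigma(U)$ is contained in $\{\tau^2=p(x,\xi)\}$ and is a union of maximally extended bicharacteristics of $p-\tau^2$.
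\end{theorem}

We translate it into estimates on the sequence $u_j$.

\begin{lemma}\label{l1}
$i)$ Let $\varphi\in G_0^{1+}$ be supported in an analytic chart of $\R^n$. Let $F\subset\R^n$ be a closed set such that, in this chart, $\supp\varphi\times F$ does not meet $\Lambda_+$. Then
\begin{equation*}
|\widehat{\varphi u}(\xi)|\leq C\exp\big(-(h^{-1}+|\xi|)^{9/10}\big)\qquad\text{for }h\xi\in F.
\end{equation*}

$ii)$ If $\omega$ is a neighborhood of the spatial projection of $K$, then $\|u\|_{L^2(\omega)}$ is not $\CO(e^{-h^{-1/2}})$.
\end{lemma}

\begin{proof}
By elliptic regularity, $\|[\Delta,\chi_\infty]u\|=\CO(h^{-1})$. Then \eqref{a1} shows that the $L^2$ norm of $u$ on any fixed ball is $\CO(h^{-1}e^{C\beta})$. Consequently, the functions
\begin{equation*}
U_j(t,x)=e^{-h_j^{-1/6}}e^{-i\lambda_jt}u_j(x)
\end{equation*}
are bounded in $L^2_{\rm loc}(\R^{1+n})$. For $\epsilon=(\epsilon_j)\in\ell^1$, the sum $U_\epsilon=\sum\epsilon_jU_j$ solves $(\partial_t^2+P)U_\epsilon=0$.

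$\bullet$ We claim that, for all $\sigma>1$,
\begin{equation}\label{b1}
\WF_\sigma(U_\epsilon)\subset\big\{(t,x,\tau,\xi);\ \tau\neq0,\ (x,-\xi/\tau)\in\Lambda_+\big\}.
\end{equation}
Along a null bicharacteristic, $(x,-\xi/\tau)$ follows a trajectory of $H_p$ in $p^{-1}(1)$, in the positive direction when $t$ increases. By Theorem~\ref{t2} and Proposition~\ref{p1} $i)$, it is enough to exclude the characteristic points $(t_0,x_0,\tau,\xi)$ whose backward half-trajectory is a half-line outside of $\overline{B_1}$.

Let $E_+$ be the forward fundamental solution of the flat wave operator. Since $n$ is odd, it is supported on the light cone. Then \eqref{a1} gives
\begin{equation*}
(1-\chi_\infty)U_\epsilon=E_+*f_\epsilon,\qquad f_\epsilon=[\Delta,\chi_\infty]U_\epsilon,
\end{equation*}
and $U_\epsilon$ coincides near $(t_0,x_0)$ with $E_+*(\one_{t\geq t_1}f_\epsilon)$ for $t_1$ negative enough. The latter distribution vanishes for $t<t_1$ and solves the flat wave equation outside of $\overline{B_1}$. By Theorem~\ref{t2}, its wave front set does not meet the half-trajectory. This proves \eqref{b1}.

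$\bullet$ Next we pass from the sums to the individual terms. Let $\psi\in G_0^{1+}(]-1,0[)$ be non-negative with integral $1$, and let $0<\nu<1/\sigma$. Consider the closed cone
\begin{equation*}
\mathcal C=\{\tau=0\}\cup\{\tau<0,\ \xi/|\tau|\in F\},
\end{equation*}
and assume that $\WF_\sigma(U_\epsilon)$ does not meet $\mathcal C$ over $\R\times\supp\varphi$, for any $\epsilon\in\ell^1$. Then the continuous linear forms
\begin{equation*}
\epsilon\longmapsto e^{|(\tau,\xi)|^\nu}\,\widehat{\psi\varphi U_\epsilon}(\tau,\xi),\qquad(\tau,\xi)\in\mathcal C,
\end{equation*}
are pointwise bounded on $\ell^1$. By the Banach--Steinhaus theorem, they are uniformly bounded. We evaluate them on the $j$-th basis vector, with $\tau=-1/h_j$. Since $\int\psi(t)e^{-\beta_jt}dt\geq1$, we get
\begin{equation}\label{b2}
|\widehat{\varphi u}(\xi)|\leq Ce^{h^{-1/6}}e^{-|(h^{-1},\xi)|^\nu}\qquad\text{for }h\xi\in F.
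\end{equation}
In the situation of $i)$, the assumption holds for all $\sigma>1$ by \eqref{b1}. Taking $9/10<\nu<1/\sigma$ in \eqref{b2} gives $i)$.

$\bullet$ Finally, suppose that $\|u\|_{L^2(\omega)}=\CO(e^{-h^{-1/2}})$. For $\psi_1\in G_0^3(\R)$ and $\varphi_1\in G_0^3(\omega)$, the Paley--Wiener estimate for $\psi_1$ gives
\begin{equation*}
\big|\widehat{\psi_1\varphi_1U_j}(\tau,\xi)\big|\leq Ce^{-c|\tau+h_j^{-1}|^{1/3}}e^{-h_j^{-1/2}}\leq Ce^{-c|\tau|^{1/3}},
\end{equation*}
uniformly in $j$. Hence $\WF_3(U_\epsilon)$ has no point with $\tau\neq0$ over $\R\times\omega$. Every trajectory of $\Lambda_+$ passes over $\omega$, so \eqref{b1} and Theorem~\ref{t2} show that $\WF_3(U_\epsilon)$ is empty. We may then apply \eqref{b2} with $F=\R^n$, $\nu=1/4$ and $\varphi=1$ on $B_1$. It yields $\|u\|_{L^2(B_1)}\to0$, which contradicts the normalization.
\end{proof}

\subsection{Estimates near the trapped set}

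We set
\begin{equation*}
\varepsilon=1/100,\qquad N=\lfloor h^{-5/6}\rfloor,
\end{equation*}
and we call a quantity \emph{negligible} if it is $\CO(e^{-cN})$ for some $c>0$. By Proposition~\ref{p1} $iii)$, we can fix $0<\delta<\delta_0/3$ such that
\begin{equation}\label{b3}
|y|<1/2,\quad|\xi_Y|<\varepsilon,\quad|\xi_X-\xi_Z|<\varepsilon,\quad|\xi_Z^2-1/2|<\varepsilon\qquad\text{on }\Lambda_+\cap\{y_0\leq3\delta\}.
\end{equation}
Let $\Omega=\{|y_0|\leq2\delta,\ |y|\leq1\}\times M$.

\begin{lemma}\label{l2}
$i)$ If $L$ is one of the operators $hY$, $h(X-Z)$ and $h^2Z^2-1/2$, then
\begin{equation*}
\|L^Nu\|_{L^2(\Omega)}\leq C\varepsilon^N.
\end{equation*}

$ii)$ The $L^2$ norms of $u$ and $\nabla u$ on $\Omega\cap\{y_0\leq-\delta\text{ or }|y|\geq1/2\}$ are negligible.

$iii)$ If $\varphi(y_0,y)\in G_0^{1+}(\{\delta<y_0<2\delta,\ |y|<1\})$, then the norm of $|D_{y_0}|^{1/2}\one_{D_{y_0}\leq0}(\varphi u)$ in $L^2(dy_0\,dy\,dm)$ is negligible.
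\end{lemma}

\begin{proof}
In $i)$, we have $L=q(hW)$, where $q$ is a polynomial of degree at most $2$ and $iW$ is a real, analytic, nowhere vanishing vector field. Near each point of $\Omega$, there is an analytic chart contained in $\{y_0<3\delta\}$ in which $W=D_{x_1}$. Let $\varphi\in G_0^{1+}$ be supported in this chart and equal to $1$ near the point. By \eqref{b3}, Lemma~\ref{l1} $i)$ applies with $F=\{|q(\xi_1)|\geq\varepsilon\}$. Plancherel's formula gives
\begin{equation*}
\|L^N(\varphi u)\|\leq C\varepsilon^N+C\big\|(C\<h\xi\>)^{2N}e^{-(h^{-1}+|\xi|)^{9/10}}\big\|_{L^2(d\xi)}.
\end{equation*}
Since $\ln(C\<h\xi\>)\leq C'h^{9/10}(h^{-1}+|\xi|)^{9/10}$ and $Nh^{9/10}\to0$, the last term is $\CO(e^{-h^{-9/10}/2})$, hence $\CO(\varepsilon^N)$. As $L^N$ is a local operator, $i)$ follows by covering $\Omega$ with finitely many such charts.

The compact set in $ii)$ does not meet the spatial projection of $\Lambda_+$, by \eqref{b3} and Proposition~\ref{p1} $ii)$. So Lemma~\ref{l1} $i)$ applies near each of its points with $F=\R^n$. For $iii)$, we use a $G^{1+}$ partition of unity on $M$ and charts having $y_0$ as a coordinate. By Proposition~\ref{p1} $ii)$, we can then take $F=\{\eta_0\leq0\}$.
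\end{proof}

\subsection{Construction of the weight}

Fix $\chi_0\in C_0^\infty(]-1,1[;[0,1])$ equal to $1$ on $[-1/2,1/2]$, and let $\varsigma(z)=\sgn(z)\one_{[1/2,1]}(|z|)$. We define two functions of the commuting operators $Y_j^+$ and $Z$:
\begin{equation*}
\Phi=\varsigma(hZ)\int_{-\infty}^0\chi_0\Big(h\sum_{k=0}^3Y_{3-k}^+\frac{t^k}{k!}\Big)dt\qquad\text{and}\qquad\Theta=\varsigma(hZ)\chi_0(hY).
\end{equation*}
The classical analogue of $\Phi$ is infinite on $K$. The next lemma is the heart of the proof.

\begin{lemma}\label{l3}
The operator $\Phi$ is self-adjoint and bounded on $L^2(M)$, with
\begin{equation*}
\|\Phi\|\leq Ch^{-2/3}.
\end{equation*}
For $\gamma\in\R$, the operator $e^{-\gamma\Phi}$ preserves $C^\infty(M)$ and commutes with $\Theta$ and with all the elements of $\CW$ except $X$. Moreover,
\begin{equation}\label{b4}
e^{-\gamma\Phi}Xe^{\gamma\Phi}=X-i\gamma\Theta.
\end{equation}
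\end{lemma}

\begin{proof}
By Taylor's formula, $\sum_k\ell_{3-k}^+(s)t^k/k!=\ell_3^+(s+t)$. In the expansion \eqref{a4}, the operator $\Phi$ thus multiplies $f_\ell$ by
\begin{equation*}
\Phi_\ell(s^+)=\varsigma(h\ell_0^-)\int_{-\infty}^{s^+}\chi_0\big(h\ell_3^+(t)\big)\,dt,
\end{equation*}
understood to be $0$ when $\varsigma(h\ell_0^-)=0$. Otherwise $0<|\ell_0^-|\leq h^{-1}$, and \eqref{a3} gives $|\ell_0^+|\geq h$. The cubic polynomial $h\ell_3^+(t)$ then has a leading coefficient of modulus at least $h^2/6$. Its modulus can be less than $1$ only within the distance $(6/h^2)^{1/3}$ from one of its three complex roots. This proves the bound on $\Phi$.

For fixed $h$, the derivatives of $\Phi_\ell$ grow at most polynomially in $\ell$, locally uniformly in $s^+$. Hence $e^{-\gamma\Phi}$ preserves $C^\infty(M)$. The commutation properties hold because $\Phi_\ell$ is a multiplier which does not depend on $s^-$. Finally, $\partial_{s^+}\Phi_\ell=\varsigma(h\ell_0^-)\chi_0(h\ell_3^+(s^+))$ is the multiplier of $\Theta$, and \eqref{b4} follows.
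\end{proof}

\subsection{End of the proof of Theorem \ref{t1}}

On $\Omega$, we set
\begin{equation*}
v=e^{-\gamma\Phi}u\qquad\text{with}\qquad\gamma=16h^{-1/7},
\end{equation*}
where the weight acts on the variable in $M$ for each fixed $(y_0,y)$. Since $1/7+2/3<5/6$ and $1/7+5/6<1$, we have
\begin{equation}\label{b5}
\|e^{\pm\gamma\Phi}\|=e^{o(N)}\qquad\text{and}\qquad h\gamma N\to0.
\end{equation}
In particular, a negligible quantity remains negligible after multiplication by $\|e^{\pm\gamma\Phi}\|$ or by a power of $h^{-1}$.

Choose $\psi_1\in G_0^{1+}(\{|y|<1\})$ real and equal to $1$ for $|y|\leq1/2$. Choose $\psi_0\in C_0^\infty(]-2\delta,2\delta[)$ non-negative, equal to $1$ on $[-\delta,\delta]$, and such that $\psi_0'=-\psi_2^2$ for $y_0\geq0$, with $\psi_2\in G_0^{1+}(]\delta,2\delta[)$ real. We set $\Psi=\psi_0(y_0)\psi_1(y)^2$ and
\begin{equation*}
\<f_1,f_2\>_\Psi=\int_\Omega f_1\overline{f_2}\,\Psi\mu\,dy_0\,dy\,dm,\qquad\|f\|_\Psi^2=\<f,f\>_\Psi.
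\end{equation*}
We are going to prove that
\begin{equation}\label{b6}
\|v\|_\Psi\text{ is negligible.}
\end{equation}
By \eqref{b5}, $\|u\|_\Psi$ is then negligible as well. Since $\Psi=1$ near the spatial projection of $K$, this contradicts Lemma~\ref{l1} $ii)$ and proves the theorem.

$\bullet$ \emph{Localization of $v$ in $Y$ and $Z$.} Let $\Pi=\one_{[1/2,1]}(|hZ|)\one_{[0,1/2]}(|hY|)$. If $|z|\notin[1/2,1]$, then $|z^2-1/2|\geq1/4$. So the spectral theorem and Lemma~\ref{l2} $i)$ give
\begin{equation*}
\|(1-\Pi)u\|_\Psi\leq2^N\|(hY)^Nu\|_\Psi+4^N\|(h^2Z^2-1/2)^Nu\|_\Psi\leq C(4\varepsilon)^N.
\end{equation*}
Since $\Pi$ commutes with $\Phi$,
\begin{equation}\label{b7}
\|(1-\Pi)v\|_\Psi\text{ is negligible.}
\end{equation}

$\bullet$ \emph{Localization of $v$ in $X-Z$.} Let $L=h(X-Z)$. By \eqref{b4}, $\widetilde L:=e^{-\gamma\Phi}Le^{\gamma\Phi}=L-ih\gamma\Theta$. Set $b_k=\|\widetilde L^kv\|_\Psi$. Lemma~\ref{l2} $i)$ and \eqref{b5} yield
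\begin{equation*}
b_N=\|e^{-\gamma\Phi}L^Nu\|_\Psi\leq e^{o(N)}\varepsilon^N.
\end{equation*}
On the other hand, $\widetilde L^*=\widetilde L+2ih\gamma\Theta$ and $\|\Theta\|\leq1$. Hence, for $k\geq1$,
\begin{equation*}
b_k^2=\<\widetilde L^{k-1}v,\widetilde L^*\widetilde L^kv\>_\Psi\leq b_{k-1}(b_{k+1}+2h\gamma b_k).
\end{equation*}
Suppose that $b_1>3\varepsilon b_0$. By induction and \eqref{b5}, we get $b_{k+1}/b_k\geq3\varepsilon-2kh\gamma\geq2\varepsilon$ for all $k<N$ and $h$ small. Then $b_0\leq(2\varepsilon)^{-N}b_N\leq e^{o(N)}2^{-N}$. So \eqref{b6} holds for these values of $h$. For the remaining ones, $b_1\leq3\varepsilon b_0$, and therefore
\begin{equation}\label{b8}
\|Lv\|_\Psi\leq(3\varepsilon+h\gamma)\|v\|_\Psi.
\end{equation}
We assume \eqref{b8} from now on.

$\bullet$ \emph{Green's formula.} By Lemma~\ref{l3}, $v$ satisfies the equation obtained from $(P-\lambda^2)u=0$ by replacing $X$ with $X-i\gamma\Theta$ in \eqref{a7}. We take the scalar product with $v$ and keep the imaginary part. We have
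\begin{equation*}
\im\<(X-i\gamma\Theta)^2v,v\>_{L^2(M)}=-2\gamma\re\<Xv,\Theta v\>_{L^2(M)},
\end{equation*}
and the same identity with $X+Z$ in place of $X$. Since $\im\lambda^2=-2\beta/h$, we obtain
\begin{equation}\label{b9}
\gamma\re\Big\<h\Big(c_2X+\frac{y_0}2(X+Z)\Big)v,\Theta v\Big\>_\Psi=\beta\|v\|_\Psi^2+\frac h2\im\<P_0v,v\>_\Psi.
\end{equation}

$\bullet$ \emph{The flux term.} An integration by parts gives
\begin{equation*}
\im\<P_0v,v\>_\Psi=\im\int_\Omega\big(\partial_{y_0}\Psi\,\partial_{y_0}v+c_1\nabla_y\Psi\cdot\nabla_yv\big)\overline v\,\mu\,dy_0\,dy\,dm.
\end{equation*}
The weight commutes with all operators acting in $(y_0,y)$. So, by Lemma~\ref{l2} $ii)$, the term with $\nabla_y\Psi$ is negligible, and so is the part $y_0<0$ of the term with $\partial_{y_0}\Psi$. Set $\varphi=\psi_2\psi_1\mu^{1/2}$. With norms and scalar product in $L^2(dy_0\,dy\,dm)$, what remains is
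\begin{equation*}
-\<D_{y_0}(\varphi v),\varphi v\>\leq\big\||D_{y_0}|^{1/2}\one_{D_{y_0}\leq0}(\varphi v)\big\|^2\leq\|e^{-\gamma\Phi}\|^2\,\big\||D_{y_0}|^{1/2}\one_{D_{y_0}\leq0}(\varphi u)\big\|^2.
\end{equation*}
The right hand side is negligible by Lemma~\ref{l2} $iii)$. Thus $\im\<P_0v,v\>_\Psi$ is bounded from above by a negligible quantity.

$\bullet$ \emph{The damping term.} We write
\begin{equation*}
h\Big(c_2X+\frac{y_0}2(X+Z)\Big)=(c_2+y_0)hZ+\Big(c_2+\frac{y_0}2\Big)L.
\end{equation*}
On $\Omega$, both coefficients on the right lie in $[1/2,2]$. Moreover $hZ\Theta\geq\Pi/2$, by the definition of $\Theta$. Using \eqref{b7} and \eqref{b8}, we get, for $h$ small,
\begin{align*}
\re\Big\<h\Big(c_2X+\frac{y_0}2(X+Z)\Big)v,\Theta v\Big\>_\Psi&\geq\frac14\|\Pi v\|_\Psi^2-2(3\varepsilon+h\gamma)\|v\|_\Psi^2\\
&\geq\frac18\|v\|_\Psi^2-Ce^{-cN}.
\end{align*}

Inserting these two estimates in \eqref{b9}, we find $(\gamma/8-\beta)\|v\|_\Psi^2\leq Ce^{-cN}$. Since $\gamma/8-\beta\geq h^{-1/7}$, this gives \eqref{b6}. Theorem~\ref{t1} is proved.

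\section{Growth of the resolvent}\label{s4}

By Theorem~\ref{t1}, the cut-off resolvent is holomorphic in any strip for $|\re\lambda|$ large enough. We now show that it is nevertheless very large there. In this section and in the next one, $\chi\in C_0^\infty(\R^n)$ is equal to $1$ near the sphere $\{|x|=1\}$.

\begin{theorem}[Lower bound on the resolvent]\label{t3}
There exists $c>0$ such that, for all $\beta>0$ and all real $\lambda\geq\lambda_0(\beta)$,
\begin{equation*}
\sup_{|\zeta-\lambda|\leq\beta}\|\chi R(\zeta)\chi\|\geq\exp\big(c\beta\lambda^{1/7}\big).
\end{equation*}
\end{theorem}

Thus the polynomial estimate of \cite[Theorem 3.1]{BFRZ11} has no analogue for a general trapped set, even far from all the resonances. We deduce the theorem from the existence of quasimodes.

\subsection{Construction of quasimodes}

\begin{proposition}\label{p2}
For all real $\lambda$ large enough, there exists $u_\lambda\in C_0^\infty(\R^n)$, supported in $\{|y_0|\leq\lambda^{-2/5}\}$, such that
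\begin{equation*}
\|u_\lambda\|=1,\qquad\|(P-\lambda^2)u_\lambda\|\leq C\lambda^{6/7}\qquad\text{and}\qquad\|u_\lambda\|_{H^m}\leq C_m\lambda^m\ \text{ for all }m\geq0.
\end{equation*}
\end{proposition}

\begin{proof}
Since $\CL$ is a lattice of $\R^2$, it contains a point $(k^+,k^-)$ with $k^+=\CO(1)$ and $k^-=\lambda/\sqrt2+\CO(1)$. For $f\in\mathcal S(\R^2)$, set
\begin{equation*}
\mathcal Ef=\sum_{a\in6\Z[\sqrt2]}f(s^++a^+,s^-+a^-)\exp\big(ik^+e_0\cdot e^{a^+J}v^++ik^-e_0\cdot e^{a^-J}v^-\big).
\end{equation*}
This is a sum of left translates of $f(s^+,s^-)e^{i(k^+v_0^++k^-v_0^-)}$, and it defines a smooth function on $M$. The frequency of $v_1^-$ in the term of index $a$ is $k^-a^-$, so different terms are different Fourier modes. Hence $\|\mathcal Ef\|_{L^2(M)}=C_0\|f\|_{L^2(\R^2)}$, with $C_0$ independent of $\lambda$. By left invariance,
\begin{equation*}
X^\pm\mathcal Ef=\mathcal E(D_{s^\pm}f)\qquad\text{and}\qquad Y_j^\pm\mathcal Ef=\mathcal E\Big(k^\pm\frac{(s^\pm)^j}{j!}f\Big).
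\end{equation*}

Define $\omega>0$ by $\omega^2+(k^-)^2+k^-=\lambda^2$, so that $\omega=k^-+\CO(1)$. Take
\begin{equation*}
f(s^+,s^-)=e^{i\omega s^+}\varphi_1(\lambda^{-1/7}s^+)\,e^{-k^-(s^-)^2/2},
\end{equation*}
with $0\neq\varphi_1\in C_0^\infty(\R)$. The operator $\sum_WW^2$ acts on $f$ as
\begin{equation*}
D_{s^+}^2+(k^+)^2\sum_{j=0}^3\frac{(s^+)^{2j}}{j!^2}+\big(D_{s^-}^2+(k^-s^-)^2\big)+(k^-)^2\Big(1+\frac{(s^-)^4}4+\frac{(s^-)^6}{36}\Big).
\end{equation*}
Up to errors measured in $L^2$ and relative to $\|f\|$, these four terms applied to $f$ give respectively
\begin{equation*}
\omega^2f+\CO(\lambda^{6/7}),\qquad\CO(\lambda^{6/7}),\qquad k^-f,\qquad(k^-)^2f+\CO(1).
\end{equation*}
Moreover, $\frac12(\omega+k^-)^2=\lambda^2+\CO(\lambda)$. Therefore
\begin{equation*}
\Big\|\Big(\sum_WW^2-\lambda^2\Big)\mathcal Ef\Big\|\leq C\lambda^{6/7}\|\mathcal Ef\|,\qquad\Big\|\Big(\sum_WW^2-\frac12(X+Z)^2\Big)\mathcal Ef\Big\|\leq C\lambda\|\mathcal Ef\|.
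\end{equation*}

Let $\varphi_2\neq0$ be a smooth function supported in the unit ball of $\R^{n-10}$, and let $u_\lambda$ be the normalization of $\varphi_2(\lambda^{2/5}y_0,\lambda^{2/5}y)\,\mathcal Ef$. By \eqref{a7},
\begin{equation*}
P=P_0+\big(1-y_0^3-y_0|y|^2\big)\sum_WW^2-y_0\Big(\sum_WW^2-\frac12(X+Z)^2\Big).
\end{equation*}
Applied to $u_\lambda$, the operators $P_0$ and $(y_0^3+y_0|y|^2)\sum_WW^2$ give $\CO(\lambda^{4/5})$, and the last term gives $\CO(\lambda^{3/5})$. This proves the estimate on $(P-\lambda^2)u_\lambda$. Finally, the explicit form of $u_\lambda$ shows that any product of $m$ operators among $D_{y_0}$, $D_y$ and the elements of $\CW$ maps it to $\CO(\lambda^m)$.
\end{proof}

\begin{remark}\rm
Tang and Zworski \cite{TaZw98} have shown that quasimodes which are accurate to a large enough power of $h$ produce resonances close to the real axis. For $h^2P$, Proposition~\ref{p2} gives quasimodes of accuracy $h^{8/7}$ at energy $1$, while Theorem~\ref{t1} shows that there is no resonance within the distance $h^{6/7}$. So a polynomial loss cannot be avoided in such a statement.
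\end{remark}

\subsection{End of the proof of Theorem \ref{t3}}

Let $\mathcal M$ be the supremum in the statement. For $\lambda$ large, $\chi u_\lambda=u_\lambda$ and the function
\begin{equation*}
F(\zeta)=\lambda\<R(\zeta)u_\lambda,u_\lambda\>
\end{equation*}
is holomorphic in $|\zeta-\lambda|\leq\beta$, where it is bounded by $\lambda\mathcal M$. When $\im\zeta>0$, we have $\|R(\zeta)\|\leq|\im\zeta^2|^{-1}$, and thus $|F(\zeta)|\leq1/\im\zeta$.

Let $T>6e$ be a large constant, and set $d_1=T\lambda^{-1/7}$, $d_2=Td_1$ and $\zeta_1=\lambda+id_1$. We apply $R(\zeta_1)$ to $(P-\zeta_1^2)u_\lambda=(\lambda^2-\zeta_1^2)u_\lambda+\CO(\lambda^{6/7})$ and take the scalar product with $u_\lambda$. This gives
\begin{equation*}
1=(\lambda^2-\zeta_1^2)\lambda^{-1}F(\zeta_1)+\CO(T^{-1}).
\end{equation*}
We fix $T$, independently of $\beta$, so that the last term is at most $1/2$ in modulus. Then $|F(\zeta_1)|\geq1/(6d_1)$, and so $|d_2F(\zeta_1)|\geq T/6>e$.

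Consider the half-disc $\{|\zeta-\lambda-id_2|<\beta/2,\ \im\zeta<d_2\}$. The function $|d_2F|$ is bounded by $1$ on its diameter and by $d_2\lambda\mathcal M$ on its arc. The harmonic measure of the arc, seen from $\zeta_1$, is at most $Cd_2/\beta$ with a universal constant $C$. The two constants theorem gives
\begin{equation*}
1\leq\frac{Cd_2}\beta\ln(d_2\lambda\mathcal M).
\end{equation*}
Since $d_2=T^2\lambda^{-1/7}$, Theorem~\ref{t3} follows.

\section{Large time behavior of the Schr\"odinger and wave groups}\label{s5}

We now draw the dynamical consequences. Let $P_h=h^2P$. Its resonances near the energy $1$ are the numbers $h^2\lambda^2$, where $\lambda$ is a resonance of $P$ with $\re\lambda>0$.

\begin{theorem}[Failure of the resonance expansion]\label{t4}
Let $\psi\in C_0^\infty(]1/2,2[)$ be equal to $1$ near $1$. For $h$ small enough, $P_h$ has no resonance in $[1/2,2]+i[-h^{6/7},0]$, and yet
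\begin{equation*}
\big\|\chi e^{-itP_h/h}\chi\psi(P_h)\big\|\geq1-Ch^{1/7}(1+t)\qquad\text{for all }t\geq0.
\end{equation*}
In particular, there are no constants $\mu>0$ and $K$ for which \eqref{i1} holds.
\end{theorem}

For the wave equation, let $B=\{|x|\leq2\}$, and let $C_0^\infty(B)$ be the Fr\'echet space of smooth functions supported in $B$. For $f\in C_0^\infty(B)$, let $w$ be the solution of
\begin{equation*}
(\partial_t^2-\Delta_g)w=0,\qquad w|_{t=0}=0,\qquad\partial_tw|_{t=0}=f,
\end{equation*}
and denote its local energy by
\begin{equation*}
E_f(t)=\int_B\big(|\partial_tw(t,x)|^2+|\nabla_gw(t,x)|^2\big)\,d{\rm vol}_g.
\end{equation*}

\begin{theorem}[No exponential decay of the local energy]\label{t5}
$i)$ For every $m\geq0$, there exists $c_m>0$ such that, for $t$ large enough,
\begin{equation*}
\sup\big\{E_f(t)^{1/2};\ f\in C_0^\infty(B),\ \|f\|_{H^m}\leq1\big\}\geq c_mt^{-7m}.
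\end{equation*}

$ii)$ Let $\varrho>0$ be a continuous function on $[1,+\infty[$ which decays faster than every power of $t^{-1}$. Then, for all $f$ in a residual subset of $C_0^\infty(B)$,
\begin{equation*}
\limsup_{t\to+\infty}\frac{E_f(t)}{\varrho(t)}=+\infty.
\end{equation*}
\end{theorem}

\begin{remark}\rm
Take $\varrho(t)=e^{-\sqrt t}$. For a generic smooth datum, the local energy is then not $\CO(e^{-ct})$ for any $c>0$. Yet the Fourier--Laplace transform of the solution, which is $R(\lambda)f$, is holomorphic in $\im\lambda>-\beta_0$ and has finitely many poles in every strip. By contrast, the theorem of Ralston \cite{Ra} concerns data of finite energy, and is compatible with exponential decay for smooth data.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t4}]
Suppose that $z=h^2\lambda^2$ lies in the rectangle, with $\re\lambda>0$. Then $h\re\lambda\geq2^{-1/2}$, and
\begin{equation*}
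|\im\lambda|=\frac{|\im z|}{2h^2\re\lambda}\leq2^{-1/2}h^{-1/7}\leq(\re\lambda)^{1/7}.
\end{equation*}
By Theorem~\ref{t1}, $\lambda$ is not a resonance when $h$ is small.

Let $u=u_{1/h}$ be given by Proposition~\ref{p2}. We have $\chi u=u$ and $\|(P_h-1)u\|\leq Ch^{8/7}$. By the spectral theorem,
\begin{equation*}
\|\psi(P_h)u-u\|\leq Ch^{8/7}\qquad\text{and}\qquad\|e^{-itP_h/h}u-e^{-it/h}u\|\leq Cth^{1/7}.
\end{equation*}
This proves the lower bound. For any fixed $\mu$ and $h$ small, the sum in \eqref{i1} is empty. At time $t=h^{-1/8}$, the right hand side of \eqref{i1} is therefore $\CO(h^\infty)$, whereas the norm of the left hand side is at least $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
We have $\partial_tw=\cos(t\sqrt P)f$. Since
\begin{equation*}
\|(\sqrt P-\lambda)u_\lambda\|\leq\lambda^{-1}\|(P-\lambda^2)u_\lambda\|\leq C\lambda^{-1/7},
\end{equation*}
the spectral theorem gives
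\begin{equation*}
\|\cos(t\sqrt P)u_\lambda-\cos(t\lambda)u_\lambda\|\leq Ct\lambda^{-1/7}.
\end{equation*}
For $t$ large, let $\lambda$ be the smallest element of $2\pi t^{-1}\Z$ which is larger than $(2Ct)^7$. As $u_\lambda$ is supported in $B$, we get $E_{u_\lambda}(t)^{1/2}\geq1/2$. On the other hand, $\|u_\lambda\|_{H^m}\leq C_m\lambda^m\leq C_m't^{7m}$. This proves $i)$.

For $t\geq1$, the maps $f\mapsto(E_f(t)/\varrho(t))^{1/2}$ are continuous seminorms on $C_0^\infty(B)$. If they were pointwise bounded on a non-meagre set, the Banach--Steinhaus theorem would bound all of them by $C\|f\|_{H^m}$ for one $m$. This contradicts $i)$. So $\sup_{t\geq1}E_f(t)/\varrho(t)=+\infty$ for $f$ in a residual set. Since $E_f$ is bounded by the total energy and $\varrho$ is continuous and positive, $ii)$ follows.
\end{proof}

\appendix

\section{The trapped set}\label{sA}

We prove here Proposition~\ref{p1}. By \eqref{a5} and \eqref{a6}, the trajectories of $H_p$ satisfy
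\begin{equation*}
\dot r=2\eta_0\qquad\text{and}\qquad\dot\eta_0=-\partial_rA\geq0
\end{equation*}
away from the origin. Near the origin they are straight lines. Hence $t\mapsto r(t)$ is convex along every trajectory.

Suppose that $r$ is constant along a piece of trajectory in $p^{-1}(1)$. Then $r>0$, $\eta_0=0$, $A(r)=1$ and $\partial_rA=0$ on this piece. By \eqref{a6}, this forces $r=1$, $A_1=0$ and $A_0=1$, which means that the piece lies in $K$.

Conversely, $K$ is invariant. Indeed $y_0$, $\eta_0$, $\eta$ and $A_1$ vanish on $K$, so that
\begin{equation*}
H_p=H_{|\xi|^2}=2\xi_XH_{\xi_X}+2\xi_ZH_{\xi_Z}\qquad\text{on }K.
\end{equation*}
By \eqref{a2}, all the brackets $\{\xi_Z,\xi_W\}$ are zero, and each $\{\xi_X,\xi_W\}$ is either zero or one of the $\xi_{Y_j^+}$. These functions vanish on $K$, so $H_p$ is tangent to $K$. A bounded convex function on $\R$ is constant, and therefore $K$ is the trapped set.

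A convex function which is unbounded from above on $]-\infty,0]$ tends to $+\infty$ as $t\to-\infty$. If it is bounded there, it is non-decreasing. Thus the trajectories outside of $\Lambda_+$ go to infinity as $t\to-\infty$, and $\Lambda_+$ is the set of points of $p^{-1}(1)$ for which $r(t)\leq r(0)$ for all $t\leq0$. In particular, $\Lambda_+$ is closed. Along a trajectory of $\Lambda_+$, the function $r$ has a limit as $t\to-\infty$. The limit set of this trajectory is then made of trajectories on which $r$ is constant, so it is contained in $K$. This proves $i)$.

Along the same trajectory, $r$ is convex and non-decreasing, with limit $1$ at $-\infty$. Hence $r\geq1$. If $r(0)>1$, convexity gives $\dot r(0)>0$, that is $\eta_0>0$. This proves $ii)$.

Finally, if $r(0)=1$, then $r(t)=1$ for all $t\leq0$, and the point belongs to $K$. So the compact sets $\Lambda_+\cap\{r\leq1+\delta\}$ decrease to $K$ as $\delta\to0$. This proves $iii)$.

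\end{document}
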